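\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Time-periodic waves on near-parallel hollow vortices in the three-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Klein--Majda--Damodaran model of near-parallel vortex filaments has time-periodic oscillations around central configurations. We construct oscillations of this type for the three-dimensional Euler equations themselves, with hollow vortex cores and no surface tension. Near every nondegenerate central configuration of $n\ge2$ vortices we find smooth flows, defined for all time, in which $n$ thin tubes carry two interacting bending waves. They are periodic in a rotating and translating frame, do not move rigidly, and have no helical, axial or planar symmetry. To first order in the amplitude, their frequencies and profiles converge to those of the model as the cores shrink. The result follows from a Lyapunov center theorem for columnar hollow vortices of any thickness. This is a quasi-linear small divisor problem in two space variables, which we solve by a Nash--Moser iteration in Lagrangian coordinates.
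\end{abstract}

\section*{Introduction}

Thin, almost vertical vortex tubes of equal circulation are expected to follow the system of Klein, Majda and Damodaran \cite{KMD},
\begin{equation}\label{kmd}
\partial_tu_j=\ii\Big(\partial_{ss}u_j+\sum_{j'\ne j}\frac{u_j-u_{j'}}{|u_j-u_{j'}|^2}\Big),\qquad j=1,\dots,n,
\end{equation}
where $u_j(t,s)\in\C$ is the position of the $j$th tube at height $s$. The straight lines $u_j=e^{\ii\omega t}a_j/\sqrt\omega$ are solutions when $a=(a_j)$ is a \emph{central configuration}, that is, a critical point of $\mathcal H_1$, where
\[
\mathcal H_\omega(x)=\sum_{j<j'}\log|x_j-x_{j'}|-\frac\omega2\sum_j|x_j|^2 .
\]
Craig, Garc\'{\i}a-Azpeitia and Yang \cite{CGY} proved that every such configuration carries standing waves of \eqref{kmd}, for a Cantor set of small amplitudes. They were motivated by Euler flows, and they noted that the passage from the Euler equations to \eqref{kmd} had not been justified. A justification on bounded time intervals would still not produce motions that recur forever. We ask here whether the Euler equations themselves have periodic oscillations around central configurations.

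The Cauchy problem for \eqref{kmd} is studied in \cite{KPV,BM}, and the model is derived from the Gross--Pitaevskii equation in \cite{JS}. For the Euler equations, Guerra and Musso \cite{GM} and Cao and Wan \cite{CW} have realized rigidly rotating helical solutions of the model. Periodic motions of concentrated vortices that are not rigid were obtained by Hassainia, Hmidi and Masmoudi in the plane \cite{HHM}, and by Garc\'{\i}a, Hassainia and Hmidi for coaxial rings \cite{GHH}. In each of these Euler constructions a symmetry reduces the flow to a scalar transport equation in two dimensions. No such reduction applies to filaments that carry more than one bending wave.

We use the classical model of a \emph{hollow vortex}, whose vibrations go back to Kelvin \cite{Ke}. An ideal fluid fills the exterior of $n$ disjoint tubes in $\C\times\R$, which are periodic in the vertical variable $x_3$. The velocity is irrotational, tends to zero far from the tubes, and has circulation $2\pi$ around each of them. The cores are massless and incompressible. Thus the boundary of each tube moves with the fluid, the pressure on it depends only on time, and its volume per period is constant. There is no surface tension and no external force.

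A central configuration is \emph{nondegenerate} if the kernel of the Hessian of $\mathcal H_1$ is spanned by the rotation $\ii a$. Examples are the pair, the regular $n$-gon for $n\neq7$ \cite{Ha}, and the collinear configuration for every $n$ \cite{Ca}. For tubes of radius $\eps$, the regime of \eqref{kmd} is
\[
s=\kappa x_3,\qquad \kappa=(2/|\log\eps|)^{1/2}.
\]

\begin{theorem}\label{T1}
Let $a$ be a nondegenerate central configuration of $n\ge2$ vortices. Let $k_1,k_2$ be nonzero integers with $|k_1|\ne|k_2|$, and let $I\Subset(0,\infty)$ be an open interval. There is $\eps_0>0$ such that, for almost every $(\eps,\omega)\in(0,\eps_0)\times I$, the following holds for a set of amplitudes $r>0$ of Lebesgue density one at $r=0$.

The Euler equations have a $C^\infty$ solution with $n$ hollow vortices, defined for all $t\in\R$ and $2\pi$-periodic in $s$, with these properties.
\begin{enumerate}
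\item[(i)] It is periodic in time in a frame that rotates with angular velocity $\omega$ and moves vertically at constant speed. The tubes do not move rigidly, and they are not invariant under any one-parameter group of isometries.
\item[(ii)] The horizontal sections of the tubes are within $O(\eps^3)+O(r)$ of discs of radius $\eps$. Their centroids are
\[
u_j(t,s)=e^{\ii\omega t}\Big(a_j^\eps+r\sum_{m=1,2}h^\eps_{j,m}\big(\lambda_m(r)t+k_ms\big)+O(r^2)\Big),
\]
uniformly in $(t,s)$. Here $\lambda_m(r)=\lambda_m+O(r)$, and $h^\eps_{j,m}(\vartheta)$ is a linear combination of $\cos\vartheta$ and $\sin\vartheta$.
\item[(iii)] As $\eps\to0$, uniformly for $\omega\in I$, we have $a_j^\eps\to a_j/\sqrt\omega$ and
\[
\lambda_m\to\lambda_m^*:=\sqrt{k_m^4+2\omega k_m^2},\qquad
h^\eps_{j,m}(\vartheta)\to\frac{a_j}{\sqrt\omega}\Big(\cos\vartheta-\ii\frac{\lambda^*_m}{k_m^2}\sin\vartheta\Big).
\]
\end{enumerate}
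\end{theorem}

The constants in $O(r)$ and $O(r^2)$ depend on $(\eps,\omega)$. Like the theorem of \cite{CGY}, this is a bifurcation result, and it does not assert that the amplitude can be kept fixed as $\eps\to0$.

The exactly reflection-symmetric case $k_2=-k_1$ of \cite{CGY} is not covered. In that case the fluid has no vertical drift through the wave pattern, and our proof uses this drift. The first order profile $\cos s\,(\cos\lambda t-\ii\lambda\sin\lambda t)$ of those standing waves is nevertheless a locally uniform limit of the profiles above. To see this, take $(k_1,k_2)=(k,-k-1)$ and $\omega$ proportional to $k^2$, use the variables $(k^2t,ks)$, and let $k\to\infty$.

Each tube has infinitely many surface modes that \eqref{kmd} does not see. The free boundary problem is quasi-linear, its dispersion has order $1/2$, and its singular sites are not separated as the method of Craig and Wayne \cite{CrWa} requires. These difficulties also occur for three-dimensional gravity waves. We borrow from that theory the idea of straightening the surface flow and averaging along it, which is due to Iooss and Plotnikov \cite{IP}, and the use of flows of pseudodifferential operators of order $1/2$ \cite{BBHM}. The closest result in technique is that of Feola, Montalto and Terracina \cite{FMT} on quasi-periodic waves near a flat surface.

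Our equilibrium is not explicit, and its linearization has variable coefficients. We take the straightening as one of the unknowns and treat the smoothing remainder by the Fredholm alternative. As a result only first Melnikov conditions are needed, and the equilibrium need not be linearly stable or have a reflection symmetry.

Section 1 formulates the problem. Section 2 states a general center theorem under three hypotheses and carries out the iteration. Section 3 constructs the approximate inverse, and Section 4 estimates the measure of the good parameters. Section 5 verifies the hypotheses for thin tubes and completes the proof of Theorem \ref{T1}. The Appendix treats the Dirichlet--Neumann operator.

\section{Relative equilibria of hollow vortices}

We work in a frame that rotates with angular velocity $\omega$, and in which the fluid at infinity has vertical velocity $c/\kappa$. The vertical period is $2\pi/\kappa$. Put $\tau=\Omega t$ and $R(x,x_3)=(\ii\omega x,0)$.

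The $j$th surface is parametrized by $Y_j(\tau,y)$, where $y=(\theta,s)$ and $Y_j-(0,s/\kappa)$ is a function on $\T^3$. Let $\nu$ be the unit normal pointing into the fluid, and let $J\,dy$ be the area element. The unknown is $U=(Y_j,\Psi_j)_{j\le n}$, with $\Psi_j:\T^3\to\R$. We often omit the index $j$.

Fix vertical lines $x=x_j^*$ inside the tubes. The velocity potential is
\[
\Phi=\sum_j\arg(x-x_j^*)+cx_3/\kappa+\phi .
\]
Here $\phi$ is the decaying harmonic function that has zero flux through each surface and satisfies $\phi\circ Y_j=\Psi_j+C_j(\tau)$ for some $C_j$. The Dirichlet--Neumann operator $G\Psi=-J\partial_\nu\phi$ is symmetric for the measure $dy$, and it annihilates functions that are constant on each surface. Set
\[
\Phi_j=\Phi-C_j,\qquad v=\nabla\Phi-R,\qquad
-P_j=\Omega\partial_\tau\Phi_j+\tfrac12|\nabla\Phi|^2-R\cdot\nabla\Phi .
\]
Each $P_j$ is the pressure up to a function of time. Given constants $H_j$, define $K$, $B$ and the tangential velocity $V\in\R^2$ on each surface by
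\begin{equation}\label{KBV}
v\circ Y-\Omega\partial_\tau Y=V\cdot\partial_yY-J^{-1}K\nu,\qquad
B_j=-P_j\circ Y_j-H_j-\frac{c^2}{2\kappa^2}.
\end{equation}
If $K=B=0$, then $U$ is an Euler flow with hollow vortices that is periodic in the moving frame. We also require that $V_j$ be a constant vector. This is a condition on the labels $y$.

A \emph{columnar equilibrium} is a rotating planar configuration, extended vertically and labelled so that $V_j=(\rho_j,c)$ with $\rho_j$ constant. It solves $K=B=0$ for every $(\Omega,c)$.

We describe a variation $u=(\delta Y,\delta\Psi)$ of $U$ by its normal part $w=(\zeta,\psi)$ and its tangential part $\chi$:
\begin{equation}\label{split}
\delta Y=J^{-1}\zeta\nu+\chi\cdot\partial_yY,\qquad \psi=\delta\Psi-\delta Y\cdot\nabla\phi .
\end{equation}
The function $\psi$ is the good unknown of water wave theory \cite{La}. Put $b=J^{-1}\partial_\nu P_j$.

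\begin{lemma}\label{Llin}
At any $U$, with $X_V=\Omega\partial_\tau+V\cdot\partial_y$,
\begin{align*}
\delta K&=X_V\zeta+\zeta\operatorname{div}V+G\psi+\operatorname{div}(K\chi),\\
\delta B&=X_V\psi-b\zeta+J^{-2}K\,G\psi+\chi\cdot\partial_yB,\\
\delta V&=-X_V\chi+\chi\cdot\partial_yV+Mw,
\end{align*}
where $M$ denotes the derivative of $V$ with respect to $w$.
\end{lemma}

\begin{proof}
A variation with $w=0$ is a relabelling $y\mapsto y+\chi(\tau,y)$. Under it $K$ transforms as a density, $B$ as a scalar and $X_V$ as a vector field. This gives the terms in $\chi$.

Now let $\chi=0$. The Eulerian variation $\delta\Phi_j$ has trace $\psi$ and normal derivative $-J^{-1}G\psi$. The density $-K$ is the flux of the divergence-free space-time field $\Omega\partial_\tau+v$ through the surface. By Cartan's formula, moving the surface changes $K$ by $\Omega\partial_\tau\zeta+\operatorname{div}(V\zeta)$. Varying $v$ adds $G\psi$. Finally,
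\[
\delta B=-b\zeta+(\Omega\partial_\tau+v\cdot\nabla)\delta\Phi_j,
\]
and we insert the expression for $v$ in \eqref{KBV}.
\end{proof}

For constant vectors $\varrho_j\in\R^2$ we write
\[
\varpi_j=(\Omega,\varrho_j),\qquad X=\varpi_j\cdot\partial_{\tau,y},\qquad
Lw=(X\zeta+G\psi,\;X\psi-b\zeta).
\]
The operator $L$ is symmetric for the pairing
\[
\langle f,w\rangle=\sum_j\int_{\T^3}(f_1\psi-f_2\zeta).
\]

Let $\mathbf 1_j$ be the pair that equals $(0,1)$ on the $j$th surface and zero on the others. When $Z$ is $\partial_3$ or the rotation field $(\ii x,0)$, put $w_Z=(-JZ\cdot\nu,\,Z\Phi_j)$. When $Z=\partial_\tau$, put $w_Z=(J\partial_\tau Y\cdot\nu,\,Z\Phi_j)$. The conservation of volume, momentum, angular momentum and energy takes the following form.

\begin{lemma}\label{Lcons}
For every $U$, $\langle(K,B),\mathbf 1_j\rangle=0$ and $\langle(K,B),w_Z\rangle=0$.
\end{lemma}

\begin{proof}
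The field $v$ has zero flux through each surface, and the enclosed volume is periodic in $\tau$. Hence $\int K_j=0$. Likewise $\int\zeta_Z=0$ on each surface.

Differentiating the definition of the pressure $P$ associated with $\Phi$ gives $-ZP=(\Omega\partial_\tau+v\cdot\nabla)Z\Phi$. So the space-time field
\[
PZ+(Z\Phi)(\Omega\partial_\tau+v)
\]
is divergence free. Its flux through a large vertical cylinder tends to zero, because $Z$ is tangent to the cylinder, $Z\Phi$ is bounded, and the radial part of $v$ is $O(|x|^{-2})$. Replacing $(\Phi,P)$ by $(\Phi_j,P_j)$ changes the field by a function of $\tau$ times $v$, or times a spatial field $Z$, and neither has flux through the $j$th surface. That flux is therefore $\int(-P_j\zeta_Z-K\psi_Z)=\int(B\zeta_Z-K\psi_Z)$. The sum over $j$ vanishes.
\end{proof}

\section{The Nash--Moser iteration}

Let $U_p$ be a family of smooth columnar equilibria, indexed by $p$ in an open set $\mathcal P\subset\R^2$. We assume that $\omega,\kappa,H_j$ and $U_p$ are real analytic in $p$, the last in every $C^\sigma$ norm. The hypotheses are as follows.

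\begin{description}
\item[(h1)] On each surface, $\rho_j\neq0$ and $b>0$.

\item[(h2)] There are integers $k_1\ne k_2$ and functions $\Omega_0\ne0$, $c_0$, $\hat w_1(\theta)$, $\hat w_2(\theta)$, analytic in $p$, with the following properties. Let $L_0$ be the operator $L$ at $U_p$ with frequencies $\varpi_j^0=(\Omega_0,\rho_j,c_0)$. Then $w_m=\hat w_me^{\ii(\tau+k_ms)}$ satisfies
\[
L_0w_m=0,\qquad\langle\partial_\tau\Re w_m,\Re w_m\rangle\ne0,\qquad m=1,2.
\]
For almost every $p$, a basis of $\ker L_0$ is
\[
(e_1,\dots,e_{n+5})=(\mathbf 1_1,\dots,\mathbf 1_n,\,w_{\rm rot},\,\Im w_1,\,\Im w_2,\,\Re w_1,\,\Re w_2),
\]
where $w_{\rm rot}$ is $w_Z$ for the rotation field.

\item[(h3)] For each $j$, $\det(\varpi^0_j,\partial_{p_1}\varpi^0_j,\partial_{p_2}\varpi^0_j)\ne0$ almost everywhere.
\end{description}

\begin{theorem}\label{T2}
Assume (h1)--(h3). For almost every $p\in\mathcal P$ there is a set of $r>0$, of density one at $0$, for which $K=B=0$ has a $C^\infty$ solution
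\[
U=U_p+ru_0+O(r^2),\qquad(\Omega,c)=(\Omega_0,c_0)+O(r).
\]
The normal part of $u_0$ is $w_*=\Re(w_1+w_2)$.
\end{theorem}

We write $\ell=(l,\xi)\in\Z\times\Z^2$ for the Fourier variable on $\T^3$. By (h3), for almost every $p$ we have $\varpi_j^0\cdot\ell\ne0$ for all $\ell\ne0$. It is therefore enough to work in a small closed square $\Q\subset\mathcal P$ on which the determinants in (h3) do not vanish, the $e_\alpha$ are independent, and $\Omega_0+k_mc_0\notin\rho_j\Z$. On $\Q$ the equation $X\chi=Mw_*$ at the equilibrium has a smooth solution, since its right side contains only the modes $e^{\pm\ii(\tau+k_ms)}$. We take this solution as the tangential part of $u_0$.

\subsection*{The augmented equation}

The new unknown is $z=(u,\Omega',c',\varrho',\beta)$, with $\varrho'\in\R^{2n}$ and $\beta\in\R^{n+3}$. Put
\[
U=U_p+r(u_0+u),\quad(\Omega,c)=(\Omega_0+\Omega',c_0+c'),\quad\varrho_j=(\rho_j,c)+r\varrho_j' .
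\]
For $e=(\zeta,\psi)$ let $e^\sharp=(\psi,-\zeta)$, so that $\langle e^\sharp,w\rangle$ is the $L^2$ product $(e,w)$. Let $w^0[u]$ and $\chi^0[u]$ be given by \eqref{split} at $U_p$. Define
\[
\F(z)=\Big(\frac{(K,B)}r+\sum_{\alpha\le n+3}\beta_\alpha e_\alpha^\sharp,\ \ \frac{V-\varrho}r,\ \ \big(w^0[u],e_\alpha\big)_{\alpha\le n+5},\ \ \int_{\T^3}\chi_j^0[u]\Big).
\]
This map extends smoothly to $r=0$, where $\F(0)=0$ for every $p$.

Let $\|\cdot\|_\sigma$ be the $H^\sigma(\T^3)$ norm plus the norm of the finite dimensional components. Pair the first component of $\F$ with
\[
\mathbf 1_j,\qquad w_{\rm rot},\qquad r^{-1}w_{\partial_\tau},\qquad (r\kappa)^{-1}\big(w_{\partial_3}-(0,c/\kappa)\big),
\]
all computed at $U$. By Lemma \ref{Lcons}, the term $(K,B)/r$ contributes nothing. As $(r,z)\to0$, the last two vectors tend to $\partial_\tau w_*$ and $\partial_sw_*$. These span the same plane as $\Im w_1,\Im w_2$, because $k_1\ne k_2$. Hence, for small $(r,z)$,
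\begin{equation}\label{beta}
|\beta|\le C\|\F(z)\|_0,\qquad\|(K,B,V-\varrho)\|_\sigma\le C_\sigma r\|\F(z)\|_\sigma .
\end{equation}
In particular, a small zero of $\F$ is an Euler flow.

We say that $z$ has \emph{degree $N$} if $u$ contains only modes $|\ell|\le N$. A family of functions has \emph{scale $N$} if $\|f\|_\sigma\le C_\sigma N^{\sigma+C}$ for all $\sigma$. It is \emph{negligible} if every norm is $O(N^{-\infty})$. If $f$ has scale $N$, then its part with $|\ell|>N^{3/2}$ is negligible, and so
\begin{equation}\label{interp}
\|f\|_\sigma\le C_\sigma N^{3\sigma/2}\|f\|_0+O(N^{-\infty}).
\end{equation}

The next two propositions are proved in Section 3. In both, $A$ is a fixed large integer, the square $\Q$ is small, $\gamma>0$ is small and fixed, $z$ is smooth, and $r+\|z\|_{5A}$ is sufficiently small. Constants may depend on $\gamma$, but not on $N$.

\begin{proposition}\label{P1}
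\emph{(a)} For $\sigma\le4A$, the derivatives in $(z,p,r)$ of order at most two of $\F:H^{\sigma+A}\to H^\sigma$ are bounded. We have $\F(0)=O(r)$ in every norm. If $z$ has degree $N$, then $\F(z)$ has scale $N$.

\emph{(b)} The numbers $\mu_{j,\pm}(\xi)\in\C$ constructed in Section 3 are $O(\langle\xi\rangle^{1/2})$. They are Lipschitz in $(p,r,z)\in\R^3\times H^A$ with constant $C\langle\xi\rangle^{1/2}$. At $r=0$, $z=0$ they do not depend on $\gamma$.
\end{proposition}

The small divisors are $\varpi_j\cdot\ell$ and
\[
d_{j,\pm}(\ell)=\ii\varpi_j\cdot\ell+\mu_{j,\pm}(\xi).
\]
Call a site $\ell\ne0$ \emph{$\gamma'$-regular} if, for all $j$ and both signs,
\[
|\varpi_j\cdot\ell|\ge\gamma'|\ell|^{-3},\qquad\text{and}\qquad|d_{j,\pm}(\ell)|\ge\gamma'|\ell|^{-3}\ \text{ when }|\ell|>1/\gamma .
\]
Let $\Q_\gamma$ be the set of $p\in\Q$ for which $\ker L_0$ is as in (h2) and every $\ell\ne0$ is $3\gamma$-regular at $r=0$, $z=0$.

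\begin{proposition}\label{P2}
The set $\Q_\gamma$ is a countable union of Borel sets $\Q'$, on each of which the following holds with uniform constants and a uniform smallness condition. There is a decomposition $D\F(z)=\A+\mathcal N+\mathcal E$ of the complexified derivative such that:
\begin{enumerate}
\item[(a)] $\|\mathcal Nh\|_\sigma\le C\|\F(z)\|_{\sigma+A}\|h\|_{\sigma+A}$ for $\sigma\le2A$.
\item[(b)] $\A$ is bijective on smooth functions. The bound $\|\A^{-1}f\|_\sigma\le C_\sigma\|f\|_{\sigma+A}$ holds for $\sigma\le A$, and for all $\sigma$ if $z=0$. If $z$ has degree $N$, then $\A^{-1}$ preserves scale $N$.
\item[(c)] If $z$ has degree $N$ and all sites $0<|\ell|\le N^{3/2}$ are $\gamma$-regular, then $\mathcal E$ maps functions of scale $N$ to negligible ones.
\end{enumerate}
\end{proposition}

\subsection*{The iteration}

Fix one set $\Q'$ and let $r$ be small. Put
\[
N_0=r^{-1/(40A+1)},\qquad N_{i+1}=N_i^{3/2},\qquad z_0=0,\qquad\mathcal G_0=\Q'.
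\]
For $p\in\mathcal G_i$ define
\[
z_{i+1}=z_i-\Pi_{N_{i+1}}\Re\big(\A^{-1}\F(z_i)\big),
\]
where $\A$ is taken at $z_i$ and $\Pi_N$ is the Fourier truncation. Let $\mathcal G_{i+1}$ be the set of $p\in\mathcal G_i$ for which all sites $N_{i+1}<|\ell|\le N_{i+2}$ are $2\gamma$-regular at $z_{i+1}$.

\begin{lemma}\label{Lit}
On $\mathcal G_i$ we have
\begin{equation}\label{ind}
\|\F(z_i)\|_0\le N_i^{-40A},\quad\|z_{i+1}-z_i\|_{5A}\le CN_i^{-31A},\quad\|z_{i+1}\|_{5A}\le Cr,
\end{equation}
and all sites $0<|\ell|\le N_{i+1}$ are $\gamma$-regular at $z_i$. On $\bigcap_i\mathcal G_i$ the sequence $z_i$ converges in $C^\infty$ to a zero of $\F$.
\end{lemma}

\begin{proof}
The first bound holds for $i=0$ because $\F(0)=O(r)$. Since $rN_1^4$ is small, Proposition \ref{P1}(b) shows that the sites $|\ell|\le N_1$ are $2\gamma$-regular at $z_0$.

Assume the first bound at step $i$, and all the assertions at earlier steps. The function $h=\A^{-1}\F(z_i)$ has scale $N_i$. Two uses of \eqref{interp} give
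\[
\|h\|_{5A}\le CN_i^{9A}\|\F(z_i)\|_0+O(N_i^{-\infty}),
\]
which proves the second bound. The third follows because $z_1=O(r)$ in every norm and $N_1^{-31A}\le r$.

A site first tested at step $i'\le i$ has $|\ell|\le N_{i'+1}$. Since that step its divisors have moved by at most $C|\ell|N_{i'}^{-31A}\le\gamma|\ell|^{-3}$. So it is still $\gamma$-regular.

It follows that $\mathcal Eh$ and $(1-\Pi_{N_{i+1}})h$ are negligible. The operator $D\F$ is real, so Taylor's formula and Proposition \ref{P2} give
\[
\|\F(z_{i+1})\|_0\le C\|\F(z_i)\|_{2A}^2+O(N_i^{-\infty})\le CN_i^{6A}\|\F(z_i)\|_0^2+O(N_i^{-\infty}).
\]
This closes the induction when $N_0$ is large.

The same inequality improves a bound $\|\F(z_i)\|_0=O(N_i^{-q})$, with $q\ge40A$, to the exponent $4q/3-4A\ge q+A$. Hence $\|\F(z_i)\|_0=O(N_i^{-\infty})$, and \eqref{interp} gives convergence in every norm.
\end{proof}

\section{Estimates of the approximate inverse}

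\subsection*{Symbols}

Fix an integer $\sigma$ and $N\ge1$, and suppose that $\|z\|_{A+\sigma'}\le C_{\sigma'}N^{\sigma'}$ for $\sigma'\le\sigma$. This holds for every $\sigma$ if $z$ has degree $N$. It holds with $N=1$ if $\sigma\le4A$ or $z=0$. With $\partial=\partial_{\tau,y}$, we use the norms
\[
\|f\|_{\sigma,q}=\sum_{|\alpha|\le\sigma}N^{-|\alpha|}\|\partial^\alpha f\|_{L^2_\tau H^q_y},
\]
where $q$ stays in a fixed bounded interval.

A symbol $\mathsf a(\tau,y,\xi)$ is \emph{controlled of order $q$} if
\[
|\partial^{\alpha+\alpha'}\partial_\xi^{\alpha''}\mathsf a|\le C_\sigma N^{|\alpha|}\langle\xi\rangle^{q-|\alpha''|}\qquad(|\alpha|\le\sigma,\ \ |\alpha'|,|\alpha''|\le A').
\]
We also require that it be Lipschitz in $(p,r,z)\in\R^3\times H^A$ for the seminorms with $\alpha=0$. The same definition applies to functions. Each operation below lowers $A'$ by a fixed amount. The number of operations does not depend on $\sigma$, $N$ or $\gamma$, and $A$ is chosen to cover the total loss.

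The operators $\Op(\mathsf a)$ act in $y$, with $\tau$ as a parameter. Homogeneous symbols are cut off near $\xi=0$. The usual boundedness, composition and adjoint formulas involve finitely many seminorms. Since $[\partial,\Op(\mathsf a)]=\Op(\partial\mathsf a)$, Leibniz' rule transfers them to controlled symbols and to the norms $\|\cdot\|_{\sigma,q}$, uniformly in $N$.

We call an operator \emph{smoothing} if it is bounded from $(\sigma,q)$ to $(\sigma,q+10)$, and is Lipschitz in $(p,r,z)$ as a map from $(0,q+1)$ to $(0,q+9)$, for $1\le q\le10$. The following is proved in the Appendix.

\begin{lemma}\label{LDN}
The operator $G$ is the sum of a smoothing operator and of operators $\Op(\mathsf g)$ that act on each surface separately. The symbol $\mathsf g$ is controlled of order $1$, and its principal part $\mathsf g_1$ is positive and elliptic. The function $b$ is controlled, and so are the derivatives of $\F$ in the finite dimensional variables. The operator $M$ and the change of variables \eqref{split} are built from $G$, derivatives and controlled functions. Proposition \ref{P1}(a) holds.
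\end{lemma}

\subsection*{Reduction to constant coefficients}

On each surface we choose an operator $S_+$, with principal symbol $\ii\sqrt{b\mathsf g_1}$, such that
\[
\mathcal R_0=S_+^2+b^{-1}(Xb)S_+-[X,S_+]+bG
\]
is smoothing. The terms of order one cancel. An error of order $q\le1/2$ is removed by subtracting from the symbol of $S_+$ that error divided by $2\ii\sqrt{b\mathsf g_1}$. This leaves an error of order $q-1/2$, so finitely many steps suffice. Put
\begin{gather*}
S_-=-S_+-b^{-1}(Xb),\\
T_1w=(\psi,\ b\zeta+S_+\psi),\qquad T_2f=(f_2,\ bf_1+S_+f_2).
\end{gather*}
Both $T_1$ and $T_2$ have explicit inverses, and a direct computation gives
\begin{equation}\label{tri}
T_2LT_1^{-1}=\begin{pmatrix}X+S_+&-1\\ \mathcal R_0&X+S_-\end{pmatrix}.
\end{equation}

Let $\eta$ be a smooth even function that vanishes near $0$ and equals $1$ outside $(-1,1)$. Let $X^\dagger$ be the Fourier multiplier on $\T^3$ with symbol
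\[
\frac{\eta(|\ell|^3\varpi_j\cdot\ell/\gamma)}{\ii\varpi_j\cdot\ell},
\]
taken to be $0$ when the numerator vanishes. This symbol is defined for every $\varpi_j$. It is $O(|\ell|^3)$, and its derivative in $\varpi_j$ is $O(|\ell|^7)$. Thus $X^\dagger$ preserves controlled symbols, and it preserves real ones. Write
\begin{equation}\label{hom}
\mathsf a=\bar{\mathsf a}(\xi)+XX^\dagger\mathsf a+\mathsf a^\flat,
\end{equation}
where $\bar{\mathsf a}$ is the average over $\T^3$. Under the assumptions of Proposition \ref{P2}(c), $\mathsf a^\flat$ contains only modes $|\ell|>N^{3/2}$, and so it is negligible.

\begin{lemma}\label{Lred}
There are operators $W_\pm$, bounded with bounded inverses in the norms $\|\cdot\|_{\sigma,q}$, and multipliers $\mu_{j,\pm}$ as in Proposition \ref{P1}(b), such that
\[
X+S_\pm=W_\pm\big(X+\mu_{j,\pm}(D_y)\big)W_\pm^{-1}+\mathcal R_\pm+\mathcal E_\pm .
\]
Here $\mathcal R_\pm$ is smoothing, and $\mathcal E_\pm$ is a finite sum of conjugates of operators $\Op(\mathsf a^\flat)$. The operators $W_\pm^{\pm1}$ are Lipschitz in $(p,r,z)$ with a loss of half a derivative in $y$.
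\end{lemma}

\begin{proof}
Consider $X+\mu(D_y)+\Op(\mathsf a)$, where $\mu$ has order $1/2$ and $\mathsf a$ has order $q\le1/2$. At the first step $\mu=0$ and $q=1/2$, and the principal part of $\mathsf a$ is imaginary by (h1). At later steps $q\le0$. Put $Q=-\Op(X^\dagger\mathsf a)$.

In every case $Q+Q^*$ has order at most zero. The energy estimate for $\partial_\vartheta f=Qf$ therefore bounds $e^{\vartheta Q}$, $|\vartheta|\le1$, on each $H_y^{q'}$. When this equation is differentiated $\alpha$ times, the additional terms satisfy
\[
N^{-|\alpha|}\|(\partial^{\alpha'}Q)\partial^{\alpha-\alpha'}f\|_{0,q'}
\le CN^{-|\alpha|+|\alpha'|-1}\|\partial^{\alpha-\alpha'}f\|_{0,q'+1}\le C\|f\|_{\sigma,q'}
\]
for $0\ne\alpha'\le\alpha$. Gronwall's inequality gives the bounds in $\|\cdot\|_{\sigma,q'}$. Duhamel's formula gives the Lipschitz dependence.

Now expand $e^{-Q}(X+\mu+\Op(\mathsf a))e^Q$ in iterated commutators with $Q$, using Taylor's formula with integral remainder. By \eqref{hom},
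\[
\Op(\mathsf a)+[X,Q]=\bar{\mathsf a}(D_y)+\Op(\mathsf a^\flat).
\]
The symbols are scalar, so each commutator of a pseudodifferential operator with $Q$ lowers the order by $1-q\ge1/2$. All the other terms thus have order at most $q-1/2$, and the integral remainder is smoothing if enough terms are taken. We replace $\mu$ by $\mu+\bar{\mathsf a}$, set $\Op(\mathsf a^\flat)$ aside, and repeat until $\Op(\mathsf a)$ is smoothing.

At $r=0$, $z=0$ the symbols are independent of $\tau$ and $s$. If $\gamma\le\min|\rho_j|$, then $\eta=1$ on all their nonzero modes. In that case $\mathsf a^\flat=0$, and $\mu$ does not depend on $\gamma$.
\end{proof}

\subsection*{Proof of Proposition \ref{P2}}

In the formulas of Lemma \ref{Llin}, replace $K,B$ by $0$ and $V$ by $\varrho$. By \eqref{beta}, this changes $D\F$ by an operator $\mathcal N$ that satisfies (a). For the moment, also write the constraints in terms of the splitting \eqref{split} at $U$ rather than at $U_p$.

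Put $\mathfrak q=(\delta\Omega,\delta c,\delta\beta)\in\C^{n+5}$. The linear system is then triangular:
\begin{align}
Lw+\mathcal B_1\mathfrak q&=f,&(w,e_\alpha)&=g_\alpha,\label{normal}\\
-X\chi-\delta\varrho'+Mw+\mathcal B_2\mathfrak q&=f',&\textstyle\int\chi_j&=g_j'.\label{tang}
\end{align}
The columns of $\mathcal B_1$ and $\mathcal B_2$ are controlled functions.

\emph{Modified divisors.} Put $\tilde d(\ell)=d(\ell)$ if $|\ell|>1/\gamma$ and $|d(\ell)|\ge\gamma|\ell|^{-3}$. Otherwise put $\tilde d(\ell)=1$. Since $\Omega\ne0$, we have $|d(\ell)|\ge|\ell|/C$ when $|l|\ge C\langle\xi\rangle$. Consequently
\begin{equation}\label{div}
|\tilde d(\ell)|^{-1}\le C\langle\xi\rangle^4\langle\ell\rangle^{-1}\qquad\text{for all }\ell .
\end{equation}
Define
\[
\mathcal D_\pm=W_\pm\tilde d_\pm(D)W_\pm^{-1},\qquad
\mathcal D=\begin{pmatrix}\mathcal D_+&-1\\0&\mathcal D_-\end{pmatrix}.
\]
By \eqref{div}, $\mathcal D^{-1}$ is bounded from $(\sigma,10)$ to $(\sigma+1,2)$. By \eqref{tri} and Lemma \ref{Lred},
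\[
T_2LT_1^{-1}=\mathcal D+\mathcal R+\mathcal E' .
\]
The operator $\mathcal R$ is smoothing, and it includes the contribution of $d-\tilde d$ for $|\ell|\le1/\gamma$. The operator $\mathcal E'$ consists of $\mathcal E_\pm$ and the rest of $d-\tilde d$. Under the assumptions of (c), that rest is a bounded multiplier supported in $|\ell|>N^{3/2}$. So $\mathcal E'$ has property (c), and we put it into $\mathcal E$.

\emph{The normal equation.} Omit $\mathcal E'$ and set $w=T_1^{-1}\mathcal D^{-1}h$. Then \eqref{normal} becomes
\begin{equation}\label{fred}
h+\mathcal R\mathcal D^{-1}h+T_2\mathcal B_1\mathfrak q=T_2f,\qquad(T_1^{-1}\mathcal D^{-1}h,e_\alpha)=g_\alpha .
\end{equation}
The operator $\mathcal R\mathcal D^{-1}$ maps $(\sigma,10)$ to $(\sigma+1,10)$. Hence \eqref{fred} is Fredholm of index zero on $L^2_\tau H_y^{10}\times\C^{n+5}$.

Let $p\in\Q_\gamma$, $r=0$ and $z=0$. Then $\mathcal E'=0$, and the homogeneous equation reads
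\[
L_0w+\delta\Omega\,\partial_\tau w_*+\delta c\,\partial_sw_*+\sum_{\alpha\le n+3}\delta\beta_\alpha e^\sharp_\alpha=0,\qquad(w,e_\alpha)=0 .
\]
Pairing with $\Re w_m$ gives $\delta\Omega+k_m\delta c=0$ for $m=1,2$, by (h2). So $\delta\Omega=\delta c=0$. Pairing with $e_1,\dots,e_{n+3}$ gives $\delta\beta=0$. Each Fourier coefficient of $w$ in $(\tau,s)$ now solves an elliptic system in $\theta$, and is therefore smooth. By (h2) and the constraints, $w=0$. Thus \eqref{fred} is invertible at $r=0$, $z=0$. Let the sets $\Q'$ be the subsets of $\Q_\gamma$ on which the norm of this inverse is at most a given integer.

We claim that the operator \eqref{fred} is norm continuous at $r=0$, $z=0$, uniformly for $p\in\Q_\gamma$. All its factors except $\tilde d^{-1}$ are Lipschitz, with losses that $\mathcal R$ absorbs. By \eqref{div}, the part of $\tilde d^{-1}$ with $|\ell|>\ell_0$ has norm $O(1/\ell_0)$ from $(0,q+4)$ to $(0,q)$. On the finitely many other sites $\tilde d^{-1}$ is uniformly continuous, because they are $3\gamma$-regular at $r=0$, $z=0$. This proves the claim.

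So \eqref{fred} has a uniformly bounded inverse on $\Q'$ when $r+\|z\|_A$ is small. The equation itself gives
\[
\|h\|_{\sigma+1,10}\le\|T_2f\|_{\sigma+1,10}+C_\sigma\big(\|h\|_{\sigma,10}+|\mathfrak q|\big).
\]
By induction, the inverse is bounded in all the higher norms.

\emph{The tangential equation.} In \eqref{tang}, replace the divisor $\ii\varpi_j\cdot\ell$ by $1$ whenever $\ell\ne0$ and its modulus is less than $\gamma|\ell|^{-3}$. This change also has property (c) and goes into $\mathcal E$. The mean of the equation determines $\delta\varrho'$, and the constraint determines the mean of $\chi$. The other modes of $\chi$ are found with a loss of three derivatives.

Finally, restore the original constraints. They differ from the ones just used by finitely many functionals of size $O(r)\|\delta u\|_0$. A Neumann series in the finite dimensional space of constraints corrects for this. The resulting operator is $\A$. Taking $N=1$ in the bounds above gives the estimate in (b), and taking general $N$ shows that $\A^{-1}$ preserves scale $N$. \qed

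\section{Measure of the good parameters}

By (h3), if $\Q$ is small there is $c_1>0$ with the following property. For each $j$ and $\ell\ne0$, one of the three functions
\[
\varpi_j^0\cdot\ell,\qquad\partial_{p_1}\varpi_j^0\cdot\ell,\qquad\partial_{p_2}\varpi_j^0\cdot\ell
\]
has modulus at least $2c_1|\ell|$ throughout $\Q$.

\begin{lemma}\label{Lmeas}
Let $|\ell|$ be large. Let $f$ be a real Borel function on a subset of $\Q$, with
\[
|f|\le c_1|\ell|,\qquad|f(p)-f(p')|\le c_1|\ell||p-p'|+|\ell|^{-3}.
\]
Then the set where $|\varpi^0_j\cdot\ell+f|\le3|\ell|^{-3}$ has measure at most $C|\ell|^{-4}$.
\end{lemma}

\begin{proof}
In the first of the three cases the set is empty. In the other two, it meets each line in the corresponding coordinate direction in a set of diameter at most $7|\ell|^{-4}/c_1$.
\end{proof}

Apply the lemma with $f=0$, and with $f=\Im\mu_{j,\pm}$ at $r=0$, $z=0$. Since $\sum|\ell|^{-4}$ converges on $\Z^3$, the Borel--Cantelli lemma shows that almost every $p\in\Q$ belongs to $\Q_\gamma$ for all small $\gamma$. It is therefore enough to prove Theorem \ref{T2} on one set $\Q'$.

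\begin{lemma}\label{Llip}
For $p,p'\in\mathcal G_i$,
\[
\|z_{i+1}(p)-z_{i+1}(p')\|_A\le Cr|p-p'|+CN_i^{-31A}.
\]
\end{lemma}

\begin{proof}
By \eqref{ind} it suffices to estimate $h=z_i(p')-z_i(p)$. The derivative $\partial_p\F$ vanishes at $r=0$, $z=0$. It is therefore $O(r)$ in $H^{2A}$ at the iterates. Subtract the values of $\F$ at the two iterates, and expand at $(z_i(p),p)$. Using \eqref{interp}, \eqref{ind} and Proposition \ref{P2}, we obtain
\[
\|h\|_A\le C\|\A h\|_{2A}\le C\big(r|p-p'|+N_i^{-31A}+\|h\|_{3A}^2\big).
\]
The last term is absorbed, because $\|h\|^2_{3A}\le\|h\|_A\|h\|_{5A}\le Cr\|h\|_A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $N_{i+1}<|\ell|\le N_{i+2}$, and evaluate the divisors at $z_{i+1}(p)$ for $p\in\mathcal G_i$. Both $\varpi_j\cdot\ell$ and $\Im d_{j,\pm}(\ell)$ have the form $\varpi_j^0\cdot\ell+f$. By Proposition \ref{P1}(b) and Lemma \ref{Llip}, $|f|\le C(r|\ell|+|\ell|^{1/2})$ and
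\[
|f(p)-f(p')|\le C\big(r|\ell|+|\ell|^{1/2}\big)|p-p'|+C|\ell|N_i^{-31A}.
\]
For small $r$, Lemma \ref{Lmeas} applies. Summing over all sites gives
\[
\Big|\Q'\setminus\bigcap_i\mathcal G_i\Big|\le C\sum_{|\ell|>N_1}|\ell|^{-4}\le Cr^{1/(40A+1)}.
\]
The construction is Borel in $(p,r)$, and the right side is integrable against $dr/r$. By Fubini's theorem, for almost every $p\in\Q'$ the excluded amplitudes near $0$ have finite $dr/r$ measure. They therefore have density zero at $0$. For the other amplitudes, Lemma \ref{Lit} and \eqref{beta} give a smooth solution with $\|z\|_{5A}\le Cr$.
\end{proof}

\section{Verification of the hypotheses for thin cores}

Now let $p=(\eps,\omega)\in(0,\eps_0)\times I$, $\Lambda=|\log\eps|$ and $\kappa^2\Lambda=2$. At a columnar equilibrium, the quantities $J$, $G$, $\zeta$ and $b^{-1}$ differ from their planar versions by a common factor $1/\kappa$, which we drop. Let $\mathsf J$ be the rotation of $\R^2$ by $\pi/2$. Write $e_r=(\cos\theta,\sin\theta)$, $e_\theta=\mathsf Je_r$ and $D=-\ii\partial_\theta$. Let $\Pi_1$ be the projection on the first harmonics of each curve.

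\subsection{(h1) The equilibria}

Planar hollow vortices near nondegenerate point vortex equilibria were constructed by Chen, Walsh and Wheeler \cite{CWW}. We give a short construction, because we also need the identity \eqref{hess} below.

Consider the curves $Y_j=x_j+\eps(1+f_j(\theta))e_r$, with $f_j\in C^{4,1/2}$ and $\Pi_1f_j=0$. Put $v=\mathsf J\nabla\Theta$, where
\[
\Theta(x)=\sum_j\frac1{2\pi}\int\log|x-Y_j(\theta)|\,\varsigma_j(\theta)\,d\theta-\frac\omega2|x|^2 .
\]
The densities $\varsigma_j$ have mean one, and they are chosen so that $\Theta$ is constant on each curve. Then $K=0$. Modulo constants, the equation for $\varsigma$ does not contain $\log\eps$. It is analytic in $(\eps,\omega,x,f)$, and at $\eps=0$, $f=0$ its operator is $-(2|D|)^{-1}$. So $\varsigma$ is analytic, including at $\eps=0$.

Take $H_j=1/(2\eps^2)$. Then
\[
E_j:=\eps^2B_j=\tfrac12\eps^2\big(|\nabla\Theta|^2-\omega^2|x|^2\big)-\tfrac12
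\]
is analytic, with values in $C^{3,1/2}$. To first order, a deformation $f_j$ changes $\eps|\nabla\Theta|$ on the curve by $(|D|-1)f_j$. The other vortices and the rotation add to $\Theta$ the term
\[
\nabla_j\mathcal H_\omega\cdot(x-x_j)\big(1-\eps^2|x-x_j|^{-2}\big).
\]
Hence
\[
E_j=(|D|-1)f_j+2\eps\,\nabla_j\mathcal H_\omega\cdot e_r+O\big(\eps^2+\eps\|f\|+\|f\|^2\big).
\]
The implicit function theorem solves $(1-\Pi_1)E=0$, with $f=O(\eps^2)$ analytic in the centers. What remains is
\begin{equation}\label{red}
B_j=2\eps^{-1}F_j(x)\cdot e_r,\qquad F=\nabla\mathcal H_\omega+O(\eps).
\end{equation}

By nondegeneracy, there is a unique nearby $x=a/\sqrt\omega+O(\eps)$ that is orthogonal to $\mathsf Ja$ and for which $F$ is parallel to $\mathsf Ja$. The rotation identity of Lemma \ref{Lcons} gives $\sum F_j\cdot(\mathsf Jx_j+O(\eps^2))=0$. Hence $F=0$, and we have an equilibrium. Its curves are smooth, by free boundary regularity \cite{KN}. The linearized equation is elliptic, so the implicit function theorem at each $p$ gives analytic dependence in every $C^\sigma$ norm.

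On the curves, $|v|^2=\eps^{-2}+\omega^2|x|^2$. We relabel each curve proportionally to the travel time, which changes $\theta$ by $O(\eps^2)$. If $\mathsf k$ is the curvature, the normal component of the momentum equation is $\partial_\nu P=\mathsf k|v|^2+2\omega|v|+\omega^2x\cdot\nu$. Therefore
\begin{equation}\label{coef}
\rho_j=\eps^{-2}(1+O(\eps^2)),\quad J=\eps(1+O(\eps^2)),\quad b^{-1}=\eps^4(1+O(\eps^2))
\end{equation}
in $C^1$. This proves (h1).

\subsection{(h2) The linear waves}

On the mode $e^{\ii(l\tau+ks)}$ we have $X=\ii\lambda+\rho_j\partial_\theta$, with $\lambda=l\Omega+kc$. Let $G_k$ be the restriction of $G$ to this mode. The equation $Lw=0$ is equivalent to $\zeta=b^{-1}X\psi$ together with
\[
T(\lambda,k)\psi:=-Xb^{-1}X\psi-G_k\psi=0 .
\]
The operator $T:H^1\to H^{-1}$ is Fredholm of index zero, and it is Hermitian for real $\lambda$. We split functions into those that are constant on each curve and those that have mean zero on each curve.

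\begin{lemma}\label{LG}
As maps from $H^{1/2}$ to $H^{-1/2}$, we have $G_0=|D|+O(\eps^2)$ and, for fixed $k\ne0$,
\[
G_k-G_0=\begin{pmatrix}\Lambda^{-1}(1+o(1))&O(\eps/\Lambda)\\O(\eps/\Lambda)&2\eps^2k^2\Pi_1+o(\eps^2)\end{pmatrix}.
\]
\end{lemma}

\begin{proof}
Put $\varkappa=\kappa|k|$, so that $\varkappa^2\Lambda=2k^2$. Let $\mathcal S$ be the single layer operator on the curves, with the Bessel kernel $\mathrm K_0(\varkappa|Y-Y'|)/2\pi$ and the measure $d\theta'$. Let $G_k^{\rm in}$ be the Dirichlet--Neumann operator of the interiors of the curves. The jump relation gives $\mathcal S^{-1}=G_k+G_k^{\rm in}$.

Let $\mathcal S_0$ be the compression to mean-zero densities of the operator with kernel $-\log|Y-Y'|/2\pi$. In the same way, $\mathcal S_0^{-1}=G_0+G_0^{\rm in}$ on mean-zero functions.

After scaling, the curves are $O(\eps^2)$ perturbations of the unit circle. Between different curves the kernels are smooth, and each projection on mean-zero functions gains a factor $\eps$. Thus
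\[
\mathcal S_0=(2|D|)^{-1}+O(\eps^2),\quad G_0^{\rm in}=|D|+O(\eps^2),\quad G_k^{\rm in}-G_0^{\rm in}=O(\eps^2\varkappa^2).
\]
The first assertion follows.

Next use the expansion $\mathrm K_0(x)=-(1+x^2/4+\cdots)\log x+\mathsf e(x^2)$, where $\mathsf e$ is entire. Between different curves, $\mathrm K_0(\varkappa|Y-Y'|)+\log|Y-Y'|$ is a constant plus a function of $(Y,Y')$ that tends to zero with all its derivatives. On a single curve, it is a constant plus
\[
k^2\eps^2\big(1-\cos(\theta-\theta')\big),
\]
up to a kernel of operator norm $O(\eps^2\varkappa^2|\log\varkappa|)=o(\eps^2)$. It follows that
\[
\mathcal S=\begin{pmatrix}\Lambda+O(\log\Lambda)&O(\eps)\\O(\eps)&\mathcal S_0-\frac12k^2\eps^2\Pi_1+o(\eps^2)\end{pmatrix}.
\]
Block inversion gives the result.
\end{proof}

We identify $\delta\in(\C^2)^n$ with the first harmonic $(\delta_j\cdot e_\theta)_j$. The next lemma recovers the linearization of \eqref{kmd} from the Euler equations.

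\begin{lemma}\label{LM}
Fix $k$, and let $\lambda$ range over a compact subset of $\C$, which excludes $0$ if $k=0$. For small $\eps$, the Schur complement of $T(\lambda,k)$ on the first harmonics exists. It equals $2\eps^2\mathsf M_\eps$, where, uniformly in $\lambda$ and $\omega$,
\[
\mathsf M_\eps\to\mathsf M_0(\lambda,k)=D^2\mathcal H_\omega(a/\sqrt\omega)-k^2+\ii\lambda\mathsf J .
\]
The same holds for $T(0,0)$ restricted to mean-zero functions.
\end{lemma}

\begin{proof}
By \eqref{coef} and Lemma \ref{LG}, $T(0,0)=D^2-|D|+O(\eps^2)$. This operator is symmetric and annihilates constants.

Differentiate the family \eqref{red} at the equilibrium, moving the centers in the direction $\delta$. By Lemma \ref{Llin}, this gives $w=(\zeta,\psi)$ with
\[
\rho\partial_\theta\zeta+G_0\psi=0,\qquad
\rho\partial_\theta\psi-b\zeta=\delta B=2\eps^{-1}\big(D^2\mathcal H_\omega\delta+O(\eps)\big)\cdot e_r .
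\]
Here $\zeta/J=\delta\cdot e_r+O(\eps^2)$. The second equation gives $\psi=-\eps^{-1}(\delta\cdot e_\theta+O(\eps^2))$ modulo constants. The two equations together give $T(0,0)\psi=-\rho\partial_\theta(b^{-1}\delta B)$. Therefore
\begin{equation}\label{hess}
\Pi_1T(0,0)\Pi_1=2\eps^2D^2\mathcal H_\omega+O(\eps^3).
\end{equation}
Moreover, \eqref{coef} gives
\[
T(\lambda,k)=T(0,0)-2\ii\eps^2\lambda\partial_\theta-(G_k-G_0)+O(\eps^4),
\]
and $-\partial_\theta$ acts on first harmonics as $\mathsf J$.

We first eliminate the constants. If $k\ne0$, Lemma \ref{LG} shows that this changes the mean-zero block by $O(\eps^2/\Lambda)$. If $k=0$ and $\lambda\ne0$, the block of constants is $\lambda^2\eps^4(1+o(1))$ and the off-diagonal blocks are $O(\eps^4)$, so the change is $O(\eps^4)$. We then eliminate the harmonics of order at least two. Their block has a bounded inverse and is coupled to the first harmonics at order $\eps^2$. This contributes $O(\eps^4)$.
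\end{proof}

Write $D^2\mathcal H_\omega(a/\sqrt\omega)=\omega(\mathsf A-1)$. The matrix $\mathsf A$ is symmetric and independent of $\omega$. It anticommutes with $\mathsf J$, because the logarithm is harmonic. So $\R^{2n}$ splits into $n$ planes that are invariant under $\mathsf J$, on which $\mathsf A$ has eigenvalues $\pm\alpha_j$ with $\alpha_j\ge0$. Thus
\begin{equation}\label{det}
\det\mathsf M_0=\prod_{j=1}^n\big((k^2+\omega)^2-\omega^2\alpha_j^2-\lambda^2\big).
\end{equation}
Homogeneity gives $\mathsf Aa=-a$, and hence $\mathsf A\mathsf Ja=\mathsf Ja$. Nondegeneracy means that exactly one $\alpha_j$ equals $1$. It follows that $\lambda_m^*$ is a simple root of $\det\mathsf M_0(\cdot,k_m)$, with null vector
\[
\delta_m^*=\big(a+\ii\lambda_m^*k_m^{-2}\mathsf Ja\big)/\sqrt\omega .
\]

By Rouch\'e's theorem, $\det\mathsf M_\eps(\cdot,k_m)$ has a unique root $\lambda_m$ near $\lambda^*_m$. This root is simple, real and analytic in $p$. Normalize its null vector by fixing the component along $a$. The null vector is then analytic in $p$ and tends to $\delta^*_m$. After multiplication by $-\eps^{-1}$, it lifts to a solution $\hat w_m=(\zeta,\psi)$ with
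\begin{equation}\label{mode}
\zeta/J=\delta_m^*\cdot e_r+o(1)\quad\text{in }L^2 .
\end{equation}

Define $\Omega_0$ and $c_0$ by $\Omega_0+k_mc_0=\lambda_m$ for $m=1,2$. The limiting phase speeds $\lambda_m^*/k_m$ are different, so $\Omega_0$ is bounded away from zero. Since $T$ is Hermitian and the root is simple,
\[
0\ne(\partial_\lambda T\psi,\psi)=2\Re\sum_j\int\ii\psi\bar\zeta\,d\theta .
\]
This number is a nonzero multiple of $\langle\partial_\tau\Re w_m,\Re w_m\rangle$.

It remains to determine $\ker L_0$. The modes $\pm(1,k_m)$ contribute exactly $\Re w_m$ and $\Im w_m$. By Lemma \ref{LM} and nondegeneracy, the mode $(0,0)$ contributes the $\mathbf 1_j$ and at most one further vector. The vector $w_{\rm rot}$ is such a vector.

Any other mode can be written $(l,k)=l_1(1,k_1)+l_2(1,k_2)$, with $l_1,l_2$ rational. Its frequency is $\lambda=l_1\lambda_1+l_2\lambda_2$, which equals $l\Omega_0\neq0$ if $k=0$. Suppose that the limit \eqref{det} vanished for all $\omega\in I$. Then, for some $j$,
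\[
(l_1\lambda_1^*+l_2\lambda_2^*)^2=(k^2+\omega)^2-\omega^2\alpha_j^2\qquad\text{identically in }\omega .
\]
The product $\lambda_1^*\lambda_2^*=|k_1k_2|\sqrt{(k_1^2+2\omega)(k_2^2+2\omega)}$ is not a polynomial, because $k_1^2\ne k_2^2$. Hence $l_1l_2=0$, say $l_2=0$. Comparing constant terms gives $l_1^2=l_1^4$. So the mode is one of those already listed, a contradiction.

By Lemma \ref{LM}, $T(\lambda,k)$ is therefore invertible at some point of the connected set $(0,\eps_0)\times I$. It is an analytic Fredholm family of index zero, so it is invertible outside a null set. There are countably many modes, and (h2) follows.

\subsection{(h3) Nondegeneracy of the frequency map}

The vector $\varpi_j^0$ is the image of $(\lambda_1,\lambda_2,\rho_j)$ under a fixed invertible matrix. So we must show that the Jacobian of
\[
(\eps,\omega)\mapsto(\lambda_1/\lambda_2,\ \rho_j/\lambda_2)
\]
is nonzero almost everywhere. As $\eps\to0$, the first component converges uniformly to $\lambda_1^*/\lambda_2^*$, which is strictly monotone in $\omega$. The second component is comparable to $\eps^{-2}$.

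Apply the Poincar\'e--Miranda theorem on a rectangle $[\eps_2,\eps_1]\times[\omega_1,\omega_2]$ with $\eps_2\ll\eps_1\ll1$. It shows that the image of the map contains an open set. By Sard's theorem the Jacobian does not vanish identically. Since it is analytic, (h3) holds.

\begin{proof}[Proof of Theorem \ref{T1}]
Apply Theorem \ref{T2}. In the frame where the fluid is at rest at infinity, the phase $\tau+k_ms$ becomes $\lambda_m(r)t+k_ms$, with $\lambda_m(r)=\Omega+k_mc$. A normal displacement $\delta\cdot e_r$ of a circle moves its centroid by $\delta$ to first order. So \eqref{mode} gives (ii) and (iii).

For (i), consider the distance $|u_1-u_2|$ as a function of $s$. Since $|k_1|\ne|k_2|$, its Fourier coefficient of index $k_m$ is
\[
\mathsf c_m(t)=rA_me^{\ii\lambda_m(r)t}+O(r^2),
\]
and $A_m\ne0$ by (iii). The distance thus depends on $s$, which excludes helical and translational symmetry. Axial symmetry is impossible for $n\ge2$ disjoint tubes of this shape.

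A rigid motion would only translate the distance function in $s$. It would therefore keep $\mathsf c_1^{k_2}\mathsf c_2^{-k_1}$ constant. But this quantity is a constant multiple of $e^{\ii(k_2-k_1)\Omega t}(1+O(r))$, and $\Omega\ne0$.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{LDN}]
Let $\mathcal O$ be the fluid domain of the equilibrium at the center of $\Q$, written in the coordinates $(x,s)$. Choose collar coordinates $(y,y_3)$ near its boundary $y_3=0$. Extend the displacement of the surfaces into the collars with a cutoff in $y_3$. Laplace's equation becomes $\operatorname{div}(g\nabla\phi)=0$ on $\mathcal O$. The matrix $g$ is a pointwise analytic function of $\kappa$, $Y$ and $\partial_yY$, and it is close to a fixed smooth positive matrix.

Let $g$ range over a small complex ball in $C^{A'}$. Apply the Lax--Milgram theorem to functions of finite Dirichlet integral that are constant on each boundary component. Together with elliptic regularity, it shows that $\phi$ and $G$ are bounded holomorphic functions of $g$.

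In a collar, factor the equation as
\[
(\partial_{y_3}-E_+)(\partial_{y_3}-E_-)\phi=\mathcal R_1\phi .
\]
Here $E_\pm$ are tangential operators of order one, whose principal symbols satisfy $\pm\Re E_\pm\ge|\xi|/C$, and $\mathcal R_1$ has order $-11$. The symbols are found in finitely many steps, by dividing each error by the difference of the two principal symbols. They are holomorphic functions of a finite jet of $g$.

Let $f$ be $(\partial_{y_3}-E_-)\phi$ multiplied by a cutoff in $y_3$. By interior regularity, $(\partial_{y_3}-E_+)f$ is bounded in $L^2_{y_3}H_y^{q+10}$ by $C\|\Psi\|_{H^q}$. G\aa rding's inequality, integrated from the interior to $y_3=0$, gives
\[
\|f|_{y_3=0}\|_{H^{q+10}}\le C\|\Psi\|_{H^q}.
\]
Thus $G=\Op(\mathsf g)+\mathcal R(g)$, where $\mathcal R(g):H^q\to H^{q+10}$ is bounded and holomorphic in $g$. For real $g$, the principal symbol $\mathsf g_1$ is $J$ times the length of $\xi$ in the induced metric. Cauchy's inequalities give the Lipschitz bounds.

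For the bounds involving $N$, extend the translations in $(\tau,\theta,s)$ to commuting flows on $\T\times\mathcal O$. The flow in $\theta$ is cut off outside the collars. Conjugating $\mathsf g$ or $\mathcal R$ by a translation has the same effect as transporting $g$ by the corresponding flow. So the iterated commutator of $\mathcal R(g)$ with $\partial$, of order $\alpha$, is a sum of terms
\[
D^m\mathcal R(g)\big[\partial^{\alpha_1}g,\dots,\partial^{\alpha_m}g\big],\qquad\alpha_1+\dots+\alpha_m=\alpha,
\]
where the derivatives of $g$ are Lie derivatives along the flows. Each term is $O(N^{|\alpha|})$, by Cauchy's inequalities. The same argument applies to $\mathsf g$, and to derivatives with respect to the parameters.

Finally, $\nabla\phi\circ Y$ is a pointwise linear combination of $\partial_y\Psi$ and $G\Psi$. Its derivatives in $(\tau,y)$, together with Laplace's equation, determine $\nabla^2\phi$ and $\partial_\tau\nabla\phi$ on the surface. Hence $K$, $B$, $V$ and $b$ are pointwise analytic functions of the parameters and of finitely many derivatives of $U$ and $G\Psi$. The division by $r$ in $\F$ is carried out by Taylor's formula with integral remainder. The remaining assertions, including Proposition \ref{P1}(a), follow from the chain rule.
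\end{proof}

\begin{thebibliography}{99}

\bibitem{BBHM} P. Baldi, M. Berti, E. Haus, R. Montalto, Time quasi-periodic gravity water waves in finite depth, Invent. Math. 214 (2018).

\bibitem{BM} V. Banica, E. Miot, Global existence and collisions for symmetric configurations of nearly parallel vortex filaments, arXiv:1107.1955.

\bibitem{Ca} F. Calogero, On the zeros of Hermite polynomials, Lett. Nuovo Cimento 20 (1977).

\bibitem{CW} D. Cao, J. Wan, Co-rotating nearly parallel helical vortices with small cross-section in 3D incompressible Euler equations, arXiv:2511.05956.

\bibitem{CWW} R. M. Chen, S. Walsh, M. H. Wheeler, Desingularization and global continuation for hollow vortices, arXiv:2303.03570.

\bibitem{CGY} W. Craig, C. Garc\'{\i}a-Azpeitia, C.-R. Yang, Standing waves in near-parallel vortex filaments, arXiv:1411.5105.

\bibitem{CrWa} W. Craig, C. E. Wayne, Newton's method and periodic solutions of nonlinear wave equations, Comm. Pure Appl. Math. 46 (1993).

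\bibitem{FMT} R. Feola, R. Montalto, S. Terracina, Time quasi-periodic three-dimensional traveling gravity water waves, arXiv:2509.10318.

\bibitem{GHH} C. Garc\'{\i}a, Z. Hassainia, T. Hmidi, Time-periodic leapfrogging vortex rings in the 3D Euler equations, arXiv:2603.21644.

\bibitem{GM} I. Guerra, M. Musso, Nearly parallel helical vortex filaments in the three dimensional Euler equations, arXiv:2502.01470.

\bibitem{HHM} Z. Hassainia, T. Hmidi, N. Masmoudi, Rigorous derivation of the leapfrogging motion for planar Euler equations, arXiv preprint (2023).

\bibitem{Ha} T. H. Havelock, The stability of motion of rectilinear vortices in ring formation, Phil. Mag. 11 (1931).

\bibitem{IP} G. Iooss, P. Plotnikov, Asymmetrical three-dimensional travelling gravity waves, Arch. Ration. Mech. Anal. 200 (2011).

\bibitem{JS} R. L. Jerrard, D. Smets, Dynamics of nearly parallel vortex filaments for the Gross--Pitaevskii equation, arXiv:2006.03827.

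\bibitem{KPV} C. Kenig, G. Ponce, L. Vega, On the interaction of nearly parallel vortex filaments, Comm. Math. Phys. 243 (2003).

\bibitem{KN} D. Kinderlehrer, L. Nirenberg, Regularity in free boundary problems, Ann. Scuola Norm. Sup. Pisa 4 (1977).

\bibitem{KMD} R. Klein, A. Majda, K. Damodaran, Simplified equations for the interaction of nearly parallel vortex filaments, J. Fluid Mech. 288 (1995).

\bibitem{La} D. Lannes, Well-posedness of the water-waves equations, J. Amer. Math. Soc. 18 (2005).

\bibitem{Ke} W. Thomson (Lord Kelvin), Vibrations of a columnar vortex, Phil. Mag. 10 (1880).

\end{thebibliography}

\end{document}
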